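\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Exact asymptotics and infinite limits for lattice animals in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the number and the shape of large bond animals on $\Z^d$ above the upper critical dimension. For sufficiently spread-out models with $d>8$, and for the nearest-neighbor model with $d$ large, we prove three statements:
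\begin{enumerate}
\item the number of animals with $n$ edges, up to translation, is asymptotic to $C\lambda^n n^{-5/2}$;
\item a uniform animal with $n$ edges converges locally to a one-ended infinite animal;
\item after rescaling by $n^{1/4}$, it converges to integrated super-Brownian excursion.
\end{enumerate}
Statements (1) and (2) need only the square condition, so they hold for the nearest-neighbor model whenever $d\ge18$. Statements (1) and (3) were proved for lattice trees by Hara and Slade (1992) and by Derbez and Slade (1998). We construct the infinite animal by the method that Cai and Ding (2024) used for incipient infinite clusters, namely quasi-multiplicativity followed by a contraction. Its uniqueness turns a classical differential inequality into an asymptotic equation in the complex disc, from which we extract the coefficients.
\end{abstract}

\maketitle

\section{Introduction}

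This paper concerns the number and the typical shape of large lattice animals. We begin with the definitions. Let $d\ge2$, and let $\mathsf S$ be either $\{x\in\Z^d:|x|_1=1\}$ (the nearest-neighbor model) or $\{x\in\Z^d:0<|x|_\infty\le L\}$ (the spread-out model). Write $x\sim y$ if $y-x\in\mathsf S$, and put $\Delta:=|\mathsf S|$. An \emph{animal} $A$ is a finite connected subgraph of this graph, possibly a single vertex. It has $|A|$ edges and $\vol(A)$ vertices. Let $a_n$ be the number of animals with $n$ edges, counted up to translation. By concatenation, the limit $\lambda:=\lim a_n^{1/n}\in[1,\infty)$ exists \cite{Kla,Kle}. The \emph{weight} of $A$ is $w(A):=\lambda^{-|A|}$, and the two-point function and susceptibility are
\begin{equation}
G_r(x):=\sum_{A\ni0,x}w(A)r^{|A|},\qquad G:=G_1,\qquad \chi(r):=\sum_{x}G_r(x).
\end{equation}
All results and proofs below remain valid if ``animal'' is read as ``lattice tree'' throughout.

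It has been predicted since \cite{LI} that $a_n\sim C\lambda^nn^{-5/2}$ when $d>8$. In general dimension, Madras \cite{Mad} proved a pattern theorem and the ratio limit $a_{n+1}/a_n\to\lambda$ (see \cite{Ratio} for further classes of clusters). The high-dimensional theory rests on the \emph{square condition} of \cite{BFG,TH}:
\begin{equation}\label{SC}
\sum_{x\in\Z^d}(G*G)(x)^2<\infty .
\end{equation}
We will also consider the following stronger hypothesis: $d>8$, and for some $c_G,C>0$,
\begin{equation}\label{GC}
G(x)\sim c_G|x|^{2-d}\ \text{ as }x\to\infty,\qquad \sum_x|x|^2G_r(x)\le \frac{C}{1-r}\ \text{ for }0<r<1 .
\end{equation}
The first part of \eqref{GC} gives $(G*G)(x)\le C(1+|x|)^{4-d}$, and hence \eqref{SC}. The lace expansion has verified these hypotheses, for both animals and trees, as follows.
\begin{itemize}
\item Consider the spread-out model with $d>8$ and $L$ large, or the nearest-neighbor model with $d$ large. Hara and Slade \cite{HS90} proved \eqref{SC}, the estimate $\chi(r)\asymp(1-r)^{-1/2}$, and the second part of \eqref{GC}. The first part of \eqref{GC} is proved in \cite{HHS} and \cite{Hara}, respectively.
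\item For the nearest-neighbor model with $d\ge18$, \eqref{SC} follows from the infrared bound of Fitzner and van der Hofstad \cite{FH}.
\end{itemize}
These are statements about generating functions at real arguments, and they do not determine individual coefficients. For lattice \emph{trees}, in the cases of the first item, Hara and Slade \cite{HS92} went on to prove the asymptotic formula for $a_n$, and Derbez and Slade \cite{DS} identified the scaling limit. To our knowledge, both problems have remained open for animals in every dimension $d\ge2$.

\subsection{The number of animals and the infinite animal}

Our first result confirms the predicted formula under the square condition alone.

\begin{theorem}\label{thm1}
Assume \eqref{SC}. Then there is $C_1\in(0,\infty)$ such that
\begin{equation}
a_n=(C_1+o(1))\,\lambda^n n^{-5/2}\qquad\text{as }n\to\infty .
\end{equation}
In particular, this holds for the nearest-neighbor model with $d\ge18$, and for the spread-out model with $d>8$ and $L$ large.
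\end{theorem}

The constant $C_1$ is expressed in \eqref{amp} through an infinite random animal, which we now describe. A function $F(A,x)$ of an animal and one of its vertices is \emph{local} if it is translation invariant and, for some $R$, depends only on the subgraph traced by the paths in $A$ of length at most $R$ from $x$. Local functions are bounded. Laws of animals containing $0$ \emph{converge locally} if the expectation of $F(A,0)$ converges for each local $F$. There are three natural ways to force the animal to be large:
\begin{enumerate}
\item take the uniform law $\mathbb P_n$ on animals with $n$ edges containing $0$, and let $n\to\infty$;
\item take the law $w(A)/G(0)$ conditioned on $|A|\ge n$, and let $n\to\infty$;
\item take the law $\vol(A)w(A)r^{|A|}/\chi(r)$, and let $r\uparrow1$.
\end{enumerate}

\begin{theorem}\label{thm2}
Assume \eqref{SC}. The three local limits above exist and coincide. Their common law $\mathbb P_\infty$ is supported on infinite one-ended graphs. Moreover, for each local $F$,
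\begin{equation}\label{lln}
\frac1{\vol(A)}\sum_{x\in A}F(A,x)\longrightarrow\mathbb E_\infty[F(A,0)]\qquad\text{in $\mathbb P_n$-probability}.
\end{equation}
\end{theorem}

Our approach comes from the construction of incipient infinite clusters (IICs) by Cai and Ding \cite{CD}, which follows Kesten \cite{Kes} and Basu and Sapozhnikov \cite{BS}. They show that long-range objects are rare, that connection probabilities factorize up to constants (\emph{quasi-multiplicativity}), and that Hopf's contraction \cite{Hopf} then erases the influence of the far boundary. Here an animal is a chain of beads, which take the place of annuli. The long-range objects are intersections between distant beads, and \eqref{SC} makes them rare. Quasi-multiplicativity is Proposition \ref{QM}.

To pass from the infinite animal to $a_n$, we mark three vertices. A typical marked animal consists of a small core and three long branches, which near the core look like independent infinite animals. This sharpens the inequality $r\chi'\le \Delta\chi^3$ to an asymptotic equation $z\chi'\approx\kappa\chi^3$, valid for complex $z$ near $1$. The equation is stable, so it controls $\chi$ even when $z$ approaches $1$ tangentially. This gives enough Fourier information to evaluate the triple convolution at each single $n$.

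\subsection{Scaling limit}

Integrated super-Brownian excursion (ISE), introduced by Aldous \cite{Ald}, is the random probability measure $\mathcal I$ on $\R^d$ whose moments are
\begin{equation}\label{ise}
\mathbb E\prod_{j=1}^m\int \ee^{\ii p_j\cdot x}\,\mathcal I(dx)=\sum_{\sigma}\int_{\R_+^{2m-1}}\|t\|\,\ee^{-\|t\|^2/2}\prod_{e\in\sigma}\ee^{-|p_e|^2t_e/2}\,dt
\end{equation}
(see \cite{DS}). Here $\sigma$ ranges over trees with leaves $0,\dots,m$ whose other vertices have degree three, $\|t\|:=\sum_et_e$, and $p_e$ is the sum of the $p_j$ over the leaves that the edge $e$ separates from $0$. Let $D(A,x)$ be half the degree of $x$ in $A$, so that $\sum_xD(A,x)=|A|$.

\begin{theorem}\label{thm3}
Assume \eqref{GC}. There is $C_2>0$ such that under $\mathbb P_n$, the probability measure $n^{-1}\sum_{x\in A}D(A,x)\,\delta_{x/(C_2n^{1/4})}$ converges in law to $\mathcal I$, for the topology of weak convergence.
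\end{theorem}

\begin{remark}[scope]
Our proofs give no rate of convergence, whereas \cite{HS92} gives one for trees. For the nearest-neighbor model with $9\le d\le17$, we claim Theorems \ref{thm1} and \ref{thm2} only conditionally on \eqref{SC}. We do not treat site animals.
\end{remark}

\textbf{Related results and borrowed ideas.} Kesten's scheme was adapted to high-dimensional percolation in \cite{CCHS}. Panis \cite{Pan} used an IIC to turn a differential inequality for the Ising susceptibility into an asymptotic equality, and our Section \ref{sec4} starts from the same idea. Asymptotics of multi-point functions for percolation were obtained in \cite{BH,CCHS2}. The bead decomposition and Lemma \ref{split} are from \cite{HS90}, and the use of the shapes $\sigma$ follows \cite{DS}. We apply the contraction in Doeblin's subtractive form. We exclude oscillations by combining Wielandt's argument from Perron--Frobenius theory with a local surgery, as in \cite{Mad}. The Fourier bound in Lemma \ref{taub} is the usual one for ternary problems in the circle method.

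\textbf{Conventions on constants.} The letter $C$ denotes a finite constant that may vary between occurrences. It may depend on the model and on objects that have been fixed, but never on $n$ or $z$. We assume \eqref{SC} from now on.

\subsection{Organization of the paper}

Section \ref{sec2} collects decompositions and diagrammatic bounds. The infinite animal is constructed in Section \ref{sec3}, and the susceptibility is estimated in the unit disc in Section \ref{sec4}. Section \ref{sec5} contains the proofs of Theorems \ref{thm1} and \ref{thm2}, and Section \ref{sec6} that of Theorem \ref{thm3}.

\section{Preliminaries}\label{sec2}

\subsection{Splitting an animal}

A \emph{pair} is an animal $A$ containing $0$ together with a vertex $x\in A$. Its \emph{reversal} is $(A-x,-x)$. Let $b_n$ be the total weight of pairs with $n$ edges. Then $b_0=1$, and $\chi(z)=\sum_nb_nz^n$ has radius of convergence $1$. We write $*$ for convolution, both of functions on $\Z^d$ and of sequences. The function $G$ is even, and $G(0)\ge1$. Hence $G\le G*G$, and so $G\in\ell^2$.

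\begin{lemma}\label{split}
If an animal $A$ contains edge-disjoint paths $P_1,\dots,P_m$ (possibly of length zero), then $A$ is an edge-disjoint union of animals $A_i\supset P_i$.
\end{lemma}

\begin{proof}
Start from $A_i=P_i$. As long as some edge is unassigned, one such edge touches some $A_i$, because $A$ is connected. Add it to that $A_i$.
\end{proof}

Since $A$ is determined by the pieces $A_i$, the total weight of animals containing edge-disjoint paths with prescribed endpoints is at most the corresponding product of two-point functions. Any three vertices of an animal are joined to a common vertex by edge-disjoint paths, and $|A|\le\Delta\vol(A)$. Therefore
\begin{equation}\label{deriv}
r\,\partial_rG_r(x)\le\Delta\,\chi(r)\,(G*G)(x),\qquad 0<r<1 .
\end{equation}
In the same way, the polynomials $\chi_N(r):=\sum_{n\le N}b_nr^n$ satisfy $r\chi_N'\le\Delta\chi_N^3$ for all $r>0$. If $\chi(1)$ were finite, they would be bounded uniformly in $N$ at some $r>1$, which is impossible. Thus
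\begin{equation}\label{div}
\chi(r)\to\infty\qquad\text{as }r\uparrow1 .
\end{equation}

\subsection{Beads and words}

A \emph{bridge} of an animal is an edge whose removal disconnects it. The components left after removing all bridges are its \emph{blocks}. They form a tree, and two vertices of one block are joined by two edge-disjoint paths. Let $\ell(A,x)$ be the number of bridges separating $0$ from $x$. Removing only these bridges cuts a pair into $\ell(A,x)+1$ \emph{beads}, which we number starting from $0\in A$ with the indices $1,2,\dots$.

\textbf{Words.} A \emph{letter} is a triple $(B,y,y')$, where $B$ is an animal with $0$ and $y$ in one block, $y'\sim y$, and $y'\notin B$. We call $B$ its bead and $y'$ its exit. A word $\gamma$ is drawn by translating the origin of each letter to the exit of the preceding one, and adding the edges $yy'$. Let $A(\gamma)$ be the resulting graph and $x(\gamma)$ the last exit. The word is \emph{valid} if its beads and its last exit are pairwise disjoint. We write $\#\gamma$ for the number of letters, $|\gamma|$ for the number of edges, and $w(\gamma):=\lambda^{-|\gamma|}$. Subwords of valid words are valid.

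Each pair consists, in a unique way, of a valid word with $\ell(A,x)$ letters followed by a last bead. Nonempty valid words correspond to the pairs in which $x\ne0$ is a leaf. Let $\Omega$ be the space of infinite words with pairwise disjoint beads. For $\alpha\in\Omega$, the graph $A(\alpha)$ is infinite and one-ended.

Let $u_j$ be the total weight of valid words with $j$ letters. By Lemma \ref{split}, the pairs with $\ell=0$ have total weight at most $\|G\|_2^2$. Consequently,
\begin{equation}\label{short}
u_j<\infty,\qquad\text{and the pairs with $\ell<j$ have finite total weight,}\qquad\forall j\ge0 .
\end{equation}

\textbf{Distant beads.} Let $G_{\ge k}(x)$ be the weight of the pairs $(A,x)$ with $\ell\ge k$. It is an even function, and it decreases to $0$ as $k\to\infty$. Put $\psi:=G\cdot(G*G)$, which is in $\ell^1$ by the Cauchy--Schwarz inequality, and
\[
f_k:=(\Delta\delta_0+\mathbf 1_{\mathsf S})*\psi*G*G_{\ge k}.
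\]
By \eqref{SC} and dominated convergence,
\begin{equation}\label{fk}
f_0\in\ell^2,\qquad \|f_k\|_2\to0\ \text{ as }k\to\infty .
\end{equation}

\begin{lemma}\label{tame}
Let $k\ge0$ and $v\in\Z^d$.
\begin{enumerate}
\item[(a)] The valid words with more than $k$ letters whose last bead contains $v$ have total weight at most $f_k(v)$.
\item[(b)] The same holds for the valid words $\gamma$ with more than $k$ letters whose first bead contains $x(\gamma)+v$.
\item[(c)] There is a nonnegative sequence $\mathsf f$ with sum at most $f_k(v)$ such that, for all $n$, the pairs with $n$ edges that contain $v$ in a bead of index greater than $k$ have total weight at most $(\mathsf f*b)_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h(v)$ be the weight of the pairs $(B,y)$ with $\ell=0$ and $v\in B$. Take two edge-disjoint paths from $0$ to $y$, and a path from $v$ stopped at the first vertex $u$ where it meets them. Applying Lemma \ref{split} to the paths $0u$, $uy$, $0y$ and $uv$ gives $h\le\psi*G$. Detaching the last letter bounds the weight in (a) by $\Delta(G_{\ge k}*h)(v)$. Detaching the first letter and reversing its bead bounds the weight in (b) by $(\mathbf 1_{\mathsf S}*G_{\ge k}*\psi*G)(v)$.

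For (c), take a path from $0$ to $x$, and a path from $v$ stopped at the first vertex $u$ where it meets the former. Then $u$ is in the same bead as $v$. Split the animal along the paths $0u$, $uv$ and $ux$. In the first piece, at least $k$ bridges separate $0$ from $u$. The first two pieces give a sequence $\mathsf f$ with sum at most $(G_{\ge k}*G)(v)\le f_k(v)$, and the third gives $b$.
\end{proof}

\subsection{Cores}

A \emph{triple} is a translation class of $(A,x_1,x_2,x_3)$ with $x_i\in A$. Consider the median of the three marks in the tree of blocks. If $x_i$ is not in this block, let $y_iy_i'$ be the first bridge on the way from it to $x_i$. The part of $A$ beyond this bridge, translated by $-y_i'$ and marked at $x_i-y_i'$, is a pair, which we call the $i$-th \emph{branch}. If $x_i$ is in the median block, the $i$-th branch is \emph{absent} and we put $y_i:=x_i$. Let $K$ be what remains of $A$ after deleting the branches and their bridges.

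A \emph{core} is a translation class $\fc=(K,(y_i,y_i')_{i\le3})$, where $y_1,y_2,y_3$ lie in one block of the animal $K$, and $y_i'\sim y_i$. Put $|\fc|:=|K|+3$ and $w(\fc):=\lambda^{-|\fc|}$. Triples with no absent branch correspond bijectively to a core and three pairs $(A_i,\cdot)$ such that $K$ and the animals $y_i'+A_i$ are pairwise disjoint.

\begin{lemma}\label{core}
The classes $(K,y_1,y_2,y_3)$ with $y_1,y_2,y_3$ in one block have finite total weight. In particular, $\sum_\fc w(\fc)<\infty$.
\end{lemma}

\begin{proof}
Take edge-disjoint paths $P,P'$ from $y_1$ to $y_2$. Take two edge-disjoint paths from $y_3$ to $y_1$, and stop them at the first vertices $u,u'$ where they meet $P\cup P'$. If $u,u'$ both lie on $P$ or both on $P'$, there are edge-disjoint paths $y_1y_2$, $y_2y_3$ and $y_3y_1$. This case has weight at most $(G*G*G)(0)\le\|G\|_2\|G*G\|_2$. Otherwise there are six edge-disjoint paths, joining each of $u,u'$ to each $y_i$. This case has weight at most $\sum_v(G*G)(v)^3\le\|G*G\|_2^3$.
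\end{proof}

\section{Existence and uniqueness of the infinite animal}\label{sec3}

A \emph{test function} is a bounded function $H$ on pairs which, for some $k$, is determined by the first $k$ letters whenever $\ell\ge k$. It then also defines a function on $\Omega$. Examples are $F(A,0)$ for local $F$, and the indicator that a pair begins with a given word $\gamma$; we denote these test functions by $F$ and $\gamma$. For $p\in\R^d$ and $|z|<1$, put
\[
\chi^p[H,H'](z)=\sum_nb^p_n[H,H']z^n:=\sum_{(A,x)}w(A)z^{|A|}\ee^{\ii p\cdot x}H(A,x)H'(A-x,-x),
\]
and $\chi^p:=\chi^p[1,1]$. By reversal, $\chi^p[H,H']=\chi^{-p}[H',H]$, and in particular $\chi^p=\chi^{-p}$.

\begin{definition}
Let $|\zeta|=1$. A finite complex measure $\eta$ on $\Omega$ is \emph{$\zeta$-Gibbs} if, for every valid word $\gamma$ and every Borel set $X\subset\Omega$,
\begin{equation}\label{gibbs}
\eta(\{\gamma\alpha:\alpha\in X\}\cap\Omega)=w(\gamma)\,\zeta^{|\gamma|}\,\eta(\{\alpha\in X:\gamma\alpha\in\Omega\}).
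\end{equation}
When $\zeta=1$ we say that $\eta$ is \emph{Gibbs}. We write $\eta(\gamma)$ for the measure of the words beginning with $\gamma$.
\end{definition}

A Gibbs probability measure satisfies $\eta(\gamma)\le w(\gamma)$, and its image under deletion of the first $k$ letters is at most $u_k\eta$. By Lemma \ref{tame}(a), the first of these bounds implies
\begin{equation}\label{tameinf}
\eta(v\text{ lies in a bead of index greater than }k)\le f_k(v).
\end{equation}

The goal of this section is the following proposition.

\begin{proposition}\label{mix}
There is exactly one Gibbs probability measure $\xi$. For all test functions $H,H'$, as $|z|\uparrow1$ and $p\to0$,
\begin{equation}\label{factor}
\chi^p[H,H'](z)=\xi(H)\xi(H')\chi^p(z)+o(\chi(|z|)).
\end{equation}
If in addition $z$ stays away from $1$, then $\chi^p(z)=o(\chi(|z|))$.
\end{proposition}

The key input is quasi-multiplicativity. Let $u_j(\gamma)$ be the total weight of the valid words with $j$ letters that begin with $\gamma$, and put $\bar u(\gamma):=\limsup_ju_j(\gamma)$. The next statement says that $\eta(\gamma)$ is, up to a constant, the product of a factor depending only on $\gamma$ and a factor depending only on $\eta$.

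\begin{proposition}\label{QM}
There is $\delta\in(0,1)$ such that every nonzero positive Gibbs measure $\eta$ and every valid word $\gamma$ satisfy
\[
\delta\,\bar u(\gamma)\,\eta(\Omega)\le\eta(\gamma)\le\bar u(\gamma)\,\eta(\Omega).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{mix} assuming Proposition \ref{QM}}

We proceed in four steps.

\textbf{Step 1: limit points are Gibbs.} Let $|z_i|<1$, $z_i\to\zeta$ with $|\zeta|=1$, and $p_i\to0$. Assume $|H'|\le1$, and put
\[
\eta_i(\gamma):=\frac{\chi^{p_i}[\gamma,H'](z_i)}{\chi(|z_i|)},\qquad\eta_i^+(\gamma):=\frac{\chi^0[\gamma,1](|z_i|)}{\chi(|z_i|)} .
\]
Deleting an initial word from a pair leaves a pair, so $|\eta_i(\gamma)|\le\eta_i^+(\gamma)\le w(\gamma)$. Pass to a subsequence along which all these numbers converge. By \eqref{div} and \eqref{short}, pairs with a bounded number of letters are negligible. By dominated convergence, the limits therefore define a probability measure $\eta^+$ and a complex measure $\eta$ on $\Omega$ with $|\eta|\le\eta^+$, and
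\begin{equation}\label{limpt}
\chi^{p_i}[H,H'](z_i)/\chi(|z_i|)\to\eta(H)\qquad\text{for every test function }H .
\end{equation}

Let $Y_\gamma$ be the union of the beads of $\gamma$, translated by $-x(\gamma)$. The pairs beginning with $\gamma\beta$ arise by attaching $\gamma$ in front of the pairs that begin with $\beta$ and avoid $Y_\gamma$. Except on the negligible short pairs, this does not change the value of $H'$, so it multiplies the summand by $w(\gamma)z_i^{|\gamma|}\ee^{\ii p_i\cdot x(\gamma)}$. If we require only the first $k$ beads to avoid $Y_\gamma$, we obtain a test function. The error is at most $\sum_{v\in Y_\gamma}f_k(v)$, by Lemma \ref{tame}(c) before the limit and by \eqref{tameinf} after it. Letting $i\to\infty$ and then $k\to\infty$ gives \eqref{gibbs} on cylinders. Hence $\eta$ is $\zeta$-Gibbs, and likewise $\eta^+$ is Gibbs.

\textbf{Step 2: contraction.} By Step 1, the set $\mathcal H$ of Gibbs probability measures contains some $\xi$. Proposition \ref{QM} gives $\eta\ge\delta\xi$ for every $\eta\in\mathcal H$. Thus $\eta\mapsto(\eta-\delta\xi)/(1-\delta)$ maps $\mathcal H$ into itself, and it multiplies total variation distances by $(1-\delta)^{-1}$. So $\operatorname{diam}\mathcal H\le(1-\delta)\operatorname{diam}\mathcal H$, that is, $\mathcal H=\{\xi\}$. Proposition \ref{QM} for the empty word also gives $U:=\sup_ju_j<\infty$.

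\textbf{Step 3: if $\zeta\neq1$, every $\zeta$-Gibbs measure vanishes.} Let $\eta\ne0$ be $\zeta$-Gibbs. By \eqref{gibbs}, $|\eta|$ is Gibbs. After normalizing, we therefore have $\eta=\varphi\xi$ with $|\varphi|=1$.

Let $\alpha$ have law $\xi$, and let $x_j$ be its $j$-th exit. By \eqref{tameinf} for the letters after $x_j$ and Lemma \ref{tame}(b) for those before it, $x_j+v$ belongs to $A(\alpha)$ with probability at most $2Uf_0(v)$. For $j\ge k$, it belongs to one of the first $k$ beads with probability at most $Uf_{j-k}(v)$. Fix a path $0=v_0,\dots,v_m$ with $2Uf_0(v_m)\le1/4$. Given $k$, take $j$ large. With probability at least $1/2$, the path translated by $x_j$ ends outside $A(\alpha)$ and misses the first $k$ beads. Hence, for some $l$, the event
\[
E:=\{x_j+v_{l-1}\text{ lies in a bead of index greater than }k,\ \ x_j+v_l\notin A(\alpha)\}
\]
has probability at least $1/(2m)$.

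On $E$, let $\Phi$ add the edge between these two vertices to that bead. This leaves $x_j$ unchanged, so $\Phi$ is injective. Partition $E$ according to the shortest prefix that has at least $j$ letters and includes the modified one. On each part, $\Phi$ replaces this prefix by a fixed word with one more edge. So \eqref{gibbs} gives $\xi(\Phi X)=\lambda^{-1}\xi(X)$ and $\eta(\Phi X)=\lambda^{-1}\zeta\eta(X)$ for $X\subset E$. Thus $\varphi\circ\Phi=\zeta\varphi$ almost everywhere on $E$.

Let $\varphi_k$ be the conditional expectation of $\varphi$ given the first $k$ letters. Since $\varphi_k\circ\Phi=\varphi_k$,
\[
\frac{|\zeta-1|}{2m}\le\int_E|\varphi\circ\Phi-\varphi|\,d\xi\le(1+\lambda)\|\varphi-\varphi_k\|_{L^1(\xi)} .
\]
The right-hand side tends to $0$ as $k\to\infty$, so $\zeta=1$.

\textbf{Step 4: conclusion.} In Step 1 we must have $\eta^+=\xi$. If $\zeta\ne1$, then $\eta=0$, which gives the last assertion of the proposition. If $\zeta=1$, then $\xi+\operatorname{Re}\eta$ and $\xi+\operatorname{Im}\eta$ are positive Gibbs measures, so $\eta=\eta(\Omega)\xi$. In both cases \eqref{limpt} yields
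\[
\chi^p[H,H'](z)=\xi(H)\chi^p[1,H'](z)+o(\chi(|z|)).
\]
Applying this again to $\chi^p[1,H']=\chi^{-p}[H',1]$ proves \eqref{factor}.\qed

\subsection{Proof of Proposition \ref{QM}}

The idea is to glue a long extension of $\gamma$ to an independent sample of $\eta$. The far end of the extension must be sparse uniformly in $\gamma$, and we ensure this through the choice of its length.

Normalize $\eta(\Omega)=1$. The upper bound follows by summing $\eta(\gamma')\le w(\gamma')$ over the extensions $\gamma'$ of $\gamma$ with $j$ letters. For the lower bound, assume $\bar u(\gamma)>0$. We can choose $j_0\ge\#\gamma$ and an infinite set of integers $j$ along which $u_j(\gamma)\to\bar u(\gamma)$ and
\begin{equation}\label{record}
u_i(\gamma)\le2u_j(\gamma)\qquad\text{for all }j_0\le i\le j .
\end{equation}
This is clear if $\bar u(\gamma)<\infty$, and otherwise we take record times. From now on, $j\to\infty$ in this set.

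Sample an extension $\gamma'$ of $\gamma$ with $j$ letters from the law $w/u_j(\gamma)$, and put $Y:=A(\gamma')-x(\gamma')$. We bound the probability that $v$ lies in a bead of $Y$ other than the last $k$. Cut $\gamma'$ just before that bead, and distinguish whether the first part has at least $j_0$ letters. By \eqref{record} and Lemma \ref{tame}(b), the probability is at most
\begin{equation}\label{farend}
2f_k(v)+\frac{\max_{i\le j_0}u_i}{u_j(\gamma)}\,f_{j-j_0}(v).
\end{equation}
The second term tends to $0$ in $\ell^2$. By \eqref{record}, the law of the last $k$ letters is at most $2w$ when $j\ge j_0+k$.

We now make three choices, none of which depends on $\gamma$, $\eta$ or $j$. They are possible by \eqref{short} and \eqref{fk}.
\begin{itemize}
\item Choose $g\in\Z^d$ with $f_0(-g)+2\sum_vf_0(v)f_0(v-g)\le1/8$, and a path $P$ from $0$ to $g$.
\item Choose $k\ge1$ with $\sum_{v\in P}(2f_k(v)+f_k(v-g))\le1/8$.
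\item Choose a finite set $\cW$ of valid words with $k$ letters such that the other such words have total weight at most $1/24$.
\end{itemize}
Let $\alpha$ be an independent sample of $\eta$, and put $Z:=g+A(\alpha)$. Write $\gamma'=\gamma^1\gamma^2$ and $\alpha=\alpha^1\alpha^2$ with $\#\gamma^2=\#\alpha^1=k$. By \eqref{tameinf} and \eqref{farend}, for large $j$ the following hold together with probability at least $1/2$:
\begin{enumerate}
\item[(i)] $Y$ and $Z$ are disjoint;
\item[(ii)] $P$ misses the beads of $\gamma^1$ in $Y$ and the beads of $\alpha^2$ in $Z$;
\item[(iii)] $\gamma^2,\alpha^1\in\cW$.
\end{enumerate}

On this event, let $P'$ be the first subpath of $P$ that goes from $Y$ to $Z$ with no interior vertex in $Y\cup Z$. The parts of $Y$ and $Z$ drawn by $\gamma^2$ and $\alpha^1$, together with $P'$, form an animal. Root it at the start of $\gamma^2$ and mark the exit of $\alpha^1$, which is a leaf. This pair is a valid word $\beta$, and $\gamma^1\beta\alpha^2\in\Omega$. By (iii), $\beta$ belongs to a finite set $\cW'$ determined by our three choices.

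The words $\gamma^1$ and $\alpha^2$ are independent, and their laws are at most $u_kw/u_j(\gamma)$ and $u_k\eta$. In the sums below, $\tilde\gamma$ ranges over the extensions of $\gamma$ with $j-k$ letters. Using \eqref{gibbs},
\[
\begin{split}
\frac12&\le\frac{u_k^2}{u_j(\gamma)}\sum_{\beta\in\cW'}\sum_{\tilde\gamma}w(\tilde\gamma)\,\eta(\{\alpha:\tilde\gamma\beta\alpha\in\Omega\})\\
&=\frac{u_k^2}{u_j(\gamma)}\sum_{\beta\in\cW'}\frac1{w(\beta)}\sum_{\tilde\gamma}\eta(\tilde\gamma\beta)\le\frac{u_k^2\,\eta(\gamma)}{u_j(\gamma)}\sum_{\beta\in\cW'}\frac1{w(\beta)} .
\end{split}
\]
Letting $j\to\infty$ completes the proof.\qed

\section{Susceptibility in the unit disc}\label{sec4}

\subsection{Approximation of the three-point function}

For local functions $F_1,F_2,F_3$, define
\[
T_n^p[F_1,F_2,F_3]:=\sum_{\text{triples with }|A|=n}w(A)\,\ee^{\ii p\cdot(x_2-x_1)}\prod_{i=1}^3F_i(A,x_i),
\]
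and omit $p$ when it is $0$. Its asymptotics will involve the constant
\[
V:=\sum_\fc w(\fc)\;\xi^{\otimes3}\big(K\text{ and the graphs }y_i'+A(\alpha_i)\text{ are pairwise disjoint}\big).
\]

\begin{lemma}
We have $0<V<\infty$.
\end{lemma}

\begin{proof}
Finiteness follows from Lemma \ref{core}. By \eqref{fk} and \eqref{tameinf}, three independent samples of $\xi$ rooted at distant points are disjoint with positive probability. On this event, join the first to the union of the other two by a shortest path, and then join the resulting graph to the remaining sample by a shortest path. For some $k$, these two paths meet only the first $k$ beads of each sample. Together with the first $k$ letters of the samples, they form an animal with three marked leaves, namely the $k$-th exits.

There are countably many possibilities for $k$ and this marked animal, so one of them has positive probability. It consists of a core and three branches, and the branches are valid words $\beta_1,\beta_2,\beta_3$. Deleting $k$ letters maps $\xi$ to a measure that is at most $u_k\xi$. So with positive $\xi^{\otimes3}$-probability, the words $\beta_i\alpha_i$ are valid and can be attached disjointly to this core. By \eqref{gibbs}, the core contributes a positive term to $V$.
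\end{proof}

A \emph{junction} of depth $k$ is a core $\fc$ together with three valid words $\gamma_i$ of $k$ letters, placed at the points $y_i'$, such that $K$ and all their beads are pairwise disjoint. Let $\cJ$ be a finite set of junctions of depth $k$, and put
\[
V_\cJ:=\sum_{\cJ}w(\fc)\,\xi(\gamma_1)\xi(\gamma_2)\xi(\gamma_3).
\]
A \emph{relaxed triple} is a junction in $\cJ$ together with three arbitrary pairs beginning with $\gamma_1,\gamma_2,\gamma_3$. Its number of edges is $|\fc|$ plus those of the pairs, and its weight is defined accordingly. If $K$ and the three translated pairs are disjoint, it is a genuine triple, which we call \emph{$\cJ$-regular}.

\begin{lemma}\label{approx}
For each $\epsilon>0$ there is a finite set $\cJ$, whose depth may be taken arbitrarily large, with the following properties. First, $|V_\cJ-V|\le\epsilon$. Second, among the objects with $n$ edges, the triples and the relaxed triples that are not $\cJ$-regular have total weight at most
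\[
\mathcal E_n:=(\mathsf r*b*b*b)_n+(\mathsf r'*b*b)_n,
\]
where $\mathsf r,\mathsf r'$ are nonnegative summable sequences and $\|\mathsf r\|_1\le\epsilon$.
\end{lemma}

\begin{proof}
We choose a finite set $\mathcal C$ of cores, then the depth $k$, then a finite set $\cW$ of valid words with $k$ letters. Let $\cJ$ consist of all junctions made from $\mathcal C$ and $\cW$. There are four sources of error.

A triple may have a branch that is absent or has fewer than $k$ letters. By Lemma \ref{core}, \eqref{short} and $b_0=1$, such triples have weight at most $(\mathsf r'*b*b)_n$ for a summable $\mathsf r'$.

Each of the other three errors has the form $\mathsf r*b*b*b$. Triples with core outside $\mathcal C$ contribute $\sum_{\fc\notin\mathcal C}w(\fc)$ to $\|\mathsf r\|_1$. In a relaxed triple that is not disjoint, some vertex lies in a bead of index greater than $k$ of one pair, and also in $K$ or in another pair. By Lemma \ref{tame}(c) and the Cauchy--Schwarz inequality, this contributes at most
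\[
3\|f_k\|_2\sum_{\fc\in\mathcal C}w(\fc)\big(2\|f_0\|_2+\vol(K)^{1/2}\big).
\]
Finally, triples with a branch whose first $k$ letters are not in $\cW$ contribute at most $3\sum_\fc w(\fc)\sum_{\#\gamma=k,\,\gamma\notin\cW}w(\gamma)$. Making the choices in the stated order, we can bring each of these three numbers below $\epsilon/3$. By \eqref{tameinf} and $\xi(\gamma)\le w(\gamma)$, their sum also bounds $|V_\cJ-V|$.
\end{proof}

If the depth is large enough, then in a regular triple $F_i(A,x_i)$ can be computed within the $i$-th branch. Therefore
\begin{equation}\label{Tapprox}
\begin{split}
T_n^p[F_1,F_2,F_3]={}&\sum_\cJ w(\fc)\,\ee^{\ii p\cdot(y_2'-y_1')}\big(b^{-p}[\gamma_1,F_1]*b^{p}[\gamma_2,F_2]*b^0[\gamma_3,F_3]\big)_{n-|\fc|}\\
&+O(\mathcal E_n),
\end{split}
\end{equation}
where the implicit constant is $\prod_i\|F_i\|_\infty$.

\subsection{The asymptotic differential equation}

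Since $\sum_xD(A,x)=|A|$, we have $z\,\partial_z\chi^p(z)=\sum_nT_n^p[1,1,D]z^n$. Insert \eqref{Tapprox} and apply \eqref{factor} to each factor. The error term contributes at most $C\epsilon\chi(|z|)^3+C\|\mathsf r'\|_1\chi(|z|)^2$. As $\epsilon$ is arbitrary, we obtain
\begin{equation}\label{ode}
z\,\partial_z\chi^p(z)=\kappa\,\chi^p(z)^2\chi(z)+o(\chi(|z|)^3)\qquad\text{as }z\to1,\ p\to0,
\end{equation}
where $\kappa:=V\xi(D)>0$. Put $\fa:=(2\kappa)^{-1/2}$.

\begin{proposition}\label{disc}
Uniformly as $|z|\uparrow1$,
\begin{equation}\label{chidisc}
\chi(z)=\fa(1-z)^{-1/2}+o\big((1-|z|)^{-1/2}\big).
\end{equation}
If $|z|\uparrow1$, $p\to0$ and $|1-z|/(1-|z|)\to\infty$, then $\chi^p(z)=o((1-|z|)^{-1/2})$.
\end{proposition}

\begin{proof}
For real $z$ and $p=0$, \eqref{ode} reads $(\chi^{-2})'=-2\kappa+o(1)$. With \eqref{div}, this gives $\chi(r)\sim\fa(1-r)^{-1/2}$. As $s\downarrow0$, the holomorphic functions $u\mapsto\sqrt s\,\chi(\ee^{-su})$ are therefore locally bounded on $\{\operatorname{Re}u>0\}$, and they converge on the positive axis. By Vitali's theorem, they converge locally uniformly to $\fa u^{-1/2}$. This proves \eqref{chidisc} when $|1-z|/(1-|z|)$ is bounded. The remaining case of \eqref{chidisc} follows from the second assertion, which we now prove.

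If $z$ stays away from $1$, that assertion is part of Proposition \ref{mix}. So let $z=\ee^{-s+\ii\theta}$ with $\theta\to0$ and $|\theta|/s\to\infty$. For $t\ge0$, put $s_t:=|\theta|\ee^{-t}$ and
\[
y_p(t):=\fa^{-1}\sqrt{s_t}\;\chi^p(\ee^{-s_t+\ii\theta}).
\]
By \eqref{ode} and $2\kappa\fa^2=1$, uniformly in $t\ge0$,
\[
y_p'=\tfrac12\,y_p\,(y_py_0-1)+o(1),\qquad|y_p|\le1+o(1).
\]
The case already treated gives $|y_0(0)|\to2^{-1/4}<0.9$. Whenever $|y_0|=0.9$, the equation for $p=0$ shows that $|y_0|$ is strictly decreasing. Hence $|y_0(t)|\le0.9$ for all $t$. It follows that $\operatorname{Re}(y_py_0-1)\le-1/20$, and Gr\"onwall's inequality gives $|y_p(t)|\le2\ee^{-t/40}+o(1)$. Now take $t=\log(|\theta|/s)$, which tends to infinity.
\end{proof}

\section{Animals of a fixed size}\label{sec5}

The error in \eqref{chidisc} is too large to be integrated in Cauchy's formula. It can, however, be absorbed in a convolution with two further factors, provided these are bounded pointwise. We do not yet have such a bound, so we carry it as an unknown. Put
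\[
M_n:=\max_{m\le n}\sqrt{m+1}\,b_m\ge1,\qquad\varrho_m:=[z^m](1-z)^{-1/2},\qquad c:=b+\varrho .
\]
By \eqref{chidisc} for real $z$, we have $\sum_{m\le l}c_m\le C\sqrt{l+1}$. Also $c_m\le CM_n(m+1)^{-1/2}$ for $m\le n$. Bounding the factor with the larger index pointwise, we get
\begin{equation}\label{cc}
(c*c)_l\le CM_n\qquad\text{for all }l\le n .
\end{equation}
In particular, the error in Lemma \ref{approx} satisfies
\begin{equation}\label{En}
\mathcal E_n\le C\epsilon M_n\sqrt n+C\|\mathsf r'\|_1M_n ,
\end{equation}
where $C$ does not depend on $\epsilon$.

\begin{lemma}\label{taub}
Fix $N\ge3$ and $n_0\ge0$. For $j\le N$, let $q^j$ and $\tilde q^j$ be complex sequences, possibly depending on $n$, whose moduli are at most a constant times $c$. Suppose that the generating function of each $q^j-\tilde q^j$ is $o(\sqrt n)$ uniformly on the circle $|z|=\ee^{-1/n}$. Then
\[
(q^1*\dots*q^N)_{n-n_0}=(\tilde q^1*\dots*\tilde q^N)_{n-n_0}+o(M_nn^{N/2-1}).
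\]
\end{lemma}

\begin{proof}
By telescoping, it suffices to bound a convolution of $q^j-\tilde q^j$ with $N-1$ sequences dominated by $Cc$. We may restrict these $N-1$ sequences to indices at most $n$. Call two of them $q$ and $q'$, and fix $\tau\in(0,1)$.

Consider first the terms in which $q$ or $q'$ has index less than $\tau n$. Sum over that factor, apply \eqref{cc} to two other factors, and bound the remaining $N-3$ factors in $\ell^1$. These terms contribute at most $C\sqrt{\tau n+1}\,M_nn^{(N-3)/2}$.

For the other terms, restrict $q$ and $q'$ to $[\tau n,n]$. Each then has $\ell^2$ norm at most $(CM_n\tau^{-1/2})^{1/2}$, since $\|q\|_2^2\le\|q\|_\infty\|q\|_1$. Apply Cauchy's formula on $|z|=\ee^{-1/n}$. We bound the transforms of $q$ and $q'$ in $L^2$, by Parseval's identity, and all other transforms in $L^\infty$. This gives $o(\sqrt n)\,M_n\tau^{-1/2}n^{(N-3)/2}$. Let $n\to\infty$ and then $\tau\downarrow0$.
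\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{factor} and \eqref{chidisc}, Lemma \ref{taub} allows us to replace each sequence $b^0[\gamma_i,F_i]$ in \eqref{Tapprox} by $\xi(\gamma_i)\xi(F_i)\fa\varrho$. We have $(\varrho*\varrho*\varrho)_n\sim2\sqrt{n/\pi}$. Using \eqref{En} and letting $\epsilon\downarrow0$, we obtain
\begin{equation}\label{Tn}
T_n[F_1,F_2,F_3]=\frac{2V\fa^3}{\sqrt\pi}\,\xi(F_1)\xi(F_2)\xi(F_3)\sqrt n+o(M_n\sqrt n).
\end{equation}
Since $nb_n=T_n[1,1,D]$, this gives $\sqrt{n+1}\,b_n\le C+M_n/2$ for all large $n$. Taking the maximum over indices up to $n$ yields $M_n\le C+M_n/2$. Hence $\sup_nM_n<\infty$, and the error in \eqref{Tn} is $o(\sqrt n)$. Finally, $T_n[D,D,D]=n^3a_n\lambda^{-n}$ and $2V\xi(D)\fa^2=1$. So the theorem holds with
\begin{equation}\label{amp}
C_1=\Big(\frac{\xi(D)^3}{2\pi V}\Big)^{1/2}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
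Let $\mathbb P_\infty$ be the law of $A(\alpha)$ under $\xi$. It is supported on infinite one-ended graphs. For local $F$, \eqref{Tn} gives
\[
\mathbb E_n[F(A,0)]=\frac{T_n[F,D,D]}{T_n[1,D,D]}\to\xi(F).
\]
This is limit (1). Limit (2) follows because its laws are mixtures of the $\mathbb P_m$ with $m\ge n$. Limit (3) is \eqref{factor} for $H=F$, $H'=1$, $p=0$ and real $z$.

For a uniform translation class with $n$ edges, the first two moments of $n^{-1}\sum_xF(A,x)$ are
\[
\frac{T_n[F,D,D]}{T_n[D,D,D]}\to\frac{\xi(F)}{\xi(D)}\qquad\text{and}\qquad\frac{T_n[F,F,D]}{T_n[D,D,D]}\to\frac{\xi(F)^2}{\xi(D)^2}.
\]
So this variable converges in probability to $\xi(F)/\xi(D)$. The law of the class under $\mathbb P_n$ has density proportional to $\vol(A)\in[n/\Delta,n+1]$ with respect to the uniform law, so the convergence also holds under $\mathbb P_n$. Dividing by the case $F=1$ gives \eqref{lln}.
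\end{proof}

\section{Convergence to ISE}\label{sec6}

Throughout this section we assume \eqref{GC}.

\subsection{The two-point function at scale $n^{1/4}$}

\begin{lemma}\label{spatial}
There is $\varsigma>0$ such that, for each $p\in\R^d$, uniformly on $|z|=\ee^{-1/n}$,
\[
\chi^{pn^{-1/4}}(z)=\frac{\fa}{\sqrt{1-z}+\varsigma|p|^2n^{-1/2}}+o(\sqrt n).
\]
\end{lemma}

\begin{proof}
For $\operatorname{Re}u>0$, put $y_n(u,p):=n^{-1/2}\chi^{pn^{-1/4}}(\ee^{-u/n})$. For real $u$, this is the Fourier transform of the symmetric measure
\[
\mu_{n,u}:=n^{-1/2}\sum_xG_{\exp(-u/n)}(x)\,\delta_{xn^{-1/4}} .
\]
Its mass and second moment are bounded in $n$, by \eqref{chidisc} and \eqref{GC}. Thus the functions $y_n$ are locally bounded and equicontinuous. Let $y$ be a subsequential limit. For real $u$, $y(u,\cdot)$ is the Fourier transform of the weak limit $\mu_u$ of $\mu_{n,u}$.

By \eqref{ode} and \eqref{chidisc}, we have $\partial_uy=-y^2/(2\fa\sqrt u)$. Since $y$ is real and finite for all $u>0$, it follows that
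\[
y(u,p)=\frac{\fa}{\sqrt u+\omega(p)}\qquad\text{for some }\omega(p)\in[0,\infty].
\]
To identify $\omega$, integrate \eqref{deriv} to get
\[
0\le G(x)-G_{\exp(-u/n)}(x)\le C\sqrt{u/n}\,(1+|x|)^{4-d}.
\]
Together with \eqref{GC}, this yields
\[
0\le c_G|x|^{2-d}dx-\mu_u(dx)\le C\sqrt u\,|x|^{4-d}dx .
\]
So $\mu_u\to c_G|x|^{2-d}dx$ as tempered distributions when $u\downarrow0$. The Fourier transforms increase to $\fa/\omega$, and the transform of the limit is a positive multiple of $|p|^{-2}$. Hence $\omega(p)=\varsigma|p|^2$ almost everywhere, with $\varsigma>0$ independent of the subsequence. The equality holds everywhere because $y(1,\cdot)$ is continuous.

This proves the lemma when $n|1-z|$ is bounded. When $n|1-z|\to\infty$, both the left-hand side and the main term are $o(\sqrt n)$, the former by Proposition \ref{disc}.
\end{proof}

We record two facts about the main term. For $\omega\ge0$,
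\[
(\sqrt{1-z}+\omega)^{-1}=\int_0^\infty \ee^{-\omega\tau}\ee^{-\tau\sqrt{1-z}}\,d\tau ,
\]
and $\ee^{-\tau\sqrt{1-z}}$ has nonnegative coefficients. So the coefficients of the left-hand side lie between $0$ and $\varrho$. Next, for fixed $m\ge2$, $n_0\ge 0$ and $\omega_1,\dots,\omega_{2m-1}\ge0$,
\begin{equation}\label{coef}
[z^{n-n_0}]\prod_{e=1}^{2m-1}\frac1{\sqrt{1-z}+\omega_en^{-1/2}}\sim\frac{2^{m-1}n^{m-3/2}}{\sqrt\pi}\int_{\R_+^{2m-1}}\|t\|\,\ee^{-\|t\|^2/2}\prod_e\ee^{-\sqrt2\,\omega_et_e}\,dt .
\end{equation}
To see this, apply Cauchy's formula with $z=\ee^{-u/n}$ and $\operatorname{Re}u=1$. The product is bounded by $|1-z|^{-m+1/2}$, so dominated convergence applies. It gives $n^{m-3/2}$ times the inverse Laplace transform of $\prod_e(\sqrt u+\omega_e)^{-1}$ at time $1$. The inverse transform of $\ee^{-\tau\sqrt u}$ at time $1$ is $\tau\ee^{-\tau^2/4}/(2\sqrt\pi)$, and the substitution $\tau_e=\sqrt2\,t_e$ gives \eqref{coef}.

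\subsection{Proof of Theorem \ref{thm3}}

It suffices to prove that the moments in \eqref{ise} converge for $m\ge2$. Indeed, these include the first moment, which gives tightness, and the bounded variables $\int\ee^{\ii p\cdot x}\mathcal I(dx)$ have a joint law determined by their moments. We will embed most marked animals in a relaxed ensemble whose moments can be computed, and then check that the two ensembles have almost the same mass.

Sample $A$ from $\mathbb P_n$, put $x_0:=0$, and sample $x_1,\dots,x_m$ independently from $D(A,\cdot)/n$. Each outcome has probability $w(A)\prod_{j\ge1}D(A,x_j)/Z_n$, where by \eqref{Tn}
\[
Z_n=n^{m-2}T_n[1,D,D]\sim\pi^{-1/2}\fa\,\xi(D)\,n^{m-3/2}.
\]

\textbf{Good outcomes.} Fix $\epsilon>0$, and take $\cJ$ of depth $k\ge2$ from Lemma \ref{approx}. Call an outcome \emph{good} if every ordered triple of distinct indices gives a $\cJ$-regular triple, and if no further mark lies in the core of that triple or in the first $k+1$ beads of its branches.

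The law of any three marks is at most $Cn^{-1/2}w$. By \eqref{En} and $\sup_nM_n<\infty$, regularity therefore fails with probability at most $C\epsilon+o(1)$. Applying Lemma \ref{approx} again, with larger depth and arbitrarily small error, shows that the number of vertices in the core and those beads is tight. Given the translation class of $A$ and three marks, a fourth mark equals any given vertex with probability $O(1/n)$. So an outcome is good with probability at least $1-C\epsilon-o(1)$.

In a good outcome, the marks are the leaves of the subtree that they span in the tree of blocks, since no branch is absent. The branch points of this subtree have degree three, since otherwise a fourth mark would lie in a core. The subtree thus has one of the shapes $\sigma$ in \eqref{ise}. Removing the $m-1$ cores and their bridges leaves one pair for each edge of $\sigma$. At each end adjacent to a core, this pair begins with the word prescribed by the junction there.

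\textbf{The relaxed ensemble.} For each shape, fix an ordering of the three edges at every internal vertex. A \emph{relaxed outcome} consists of a shape, a junction in $\cJ$ at each internal vertex, and a pair for each edge with the prescribed words at its ends. We require $n$ edges in total, and impose no further disjointness. Its weight is the product of the weights of the cores and pairs, times the values of $D$ at the leaves $1,\dots,m$, computed within their pairs. The previous paragraph gives a weight-preserving injection from good outcomes to relaxed outcomes.

Up to a bounded error coming from the cores, $\sum_jp_j\cdot x_j$ is the sum over $e$ of the scalar product of $p_e$ with the displacement of the pair on $e$. Consider the weighted sum of $\exp(\ii n^{-1/4}\sum_jp_j\cdot x_j)$ over relaxed outcomes. Apart from phases tending to $1$, it is a finite linear combination of convolutions of $2m-1$ sequences $b^{p_en^{-1/4}}[H_e,H_e']$, where each test function is a word, $D$ or $1$. By \eqref{factor} and Lemmas \ref{spatial} and \ref{taub}, this sum equals
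\[
V_\cJ^{m-1}\,\xi(D)^m\fa^{2m-1}\sum_\sigma[z^n]\prod_{e\in\sigma}\frac1{\sqrt{1-z}+\varsigma|p_e|^2n^{-1/2}}+o(n^{m-3/2}).
\]
Here the bounded shifts of the index are immaterial, by \eqref{coef}. Divide by $Z_n$, and use \eqref{coef} and $2V\xi(D)\fa^2=1$. The quotient converges to $(V_\cJ/V)^{m-1}$ times the right-hand side of \eqref{ise} evaluated at $C_2p_1,\dots,C_2p_m$, where $C_2:=(2\sqrt2\,\varsigma)^{1/2}$.

\textbf{Comparison of masses.} Taking all $p_j=0$ shows that the relaxed outcomes have total weight $(1+O(\epsilon)+o(1))Z_n$. The good outcomes already account for $(1-C\epsilon-o(1))Z_n$. So the outcomes that are not good, in either ensemble, change the normalized sum by $O(\epsilon)+o(1)$. Letting $n\to\infty$ and then $\epsilon\downarrow0$ shows that $\mathbb E\exp(\ii n^{-1/4}\sum_jp_j\cdot x_j)$ converges to \eqref{ise} evaluated at $C_2p_1,\dots,C_2p_m$. This proves Theorem \ref{thm3}.\qed

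\begin{thebibliography}{99}

\bibitem{Ald} D. Aldous. Tree-based models for random distribution of mass. \emph{J. Stat. Phys.} 73, 1993.

\bibitem{BS} D. Basu and A. Sapozhnikov. Kesten's incipient infinite cluster and quasi-multiplicativity of crossing probabilities. \emph{Electron. Commun. Probab.} 22, 2017.

\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387, 2026.

\bibitem{BFG} A. Bovier, J. Fr\"ohlich and U. Glaus. Branched polymers and dimensional reduction. In \emph{Critical Phenomena, Random Systems, Gauge Theories}. North-Holland, 1986.

\bibitem{CD} Z. Cai and J. Ding. Incipient infinite clusters and volume growth for Gaussian free fields and loop soups on metric graphs. arXiv:2412.05709, 2024.

\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Robust construction of the incipient infinite cluster in high dimensional critical percolation. arXiv:2502.10882, 2025.

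\bibitem{CCHS2} S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe. Convergence of $k$-point functions in high dimensional percolation. arXiv:2604.08462, 2026.

\bibitem{DS} E. Derbez and G. Slade. The scaling limit of lattice trees in high dimensions. \emph{Comm. Math. Phys.} 193, 1998.

\bibitem{FH} R. Fitzner and R. van der Hofstad. NoBLE for lattice trees and lattice animals. \emph{J. Stat. Phys.} 185, 2021.

\bibitem{Hara} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.

\bibitem{HHS} T. Hara, R. van der Hofstad and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31, 2003.

\bibitem{HS90} T. Hara and G. Slade. On the upper critical dimension of lattice trees and lattice animals. \emph{J. Stat. Phys.} 59, 1990.

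\bibitem{HS92} T. Hara and G. Slade. The number and size of branched polymers in high dimensions. \emph{J. Stat. Phys.} 67, 1992.

\bibitem{Hopf} E. Hopf. An inequality for positive linear integral operators. \emph{J. Math. Mech.} 12, 1963.

\bibitem{Kes} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73, 1986.

\bibitem{Kla} D. A. Klarner. Cell growth problems. \emph{Canad. J. Math.} 19, 1967.

\bibitem{Kle} D. J. Klein. Rigorous results for branched polymer models with excluded volume. \emph{J. Chem. Phys.} 75, 1981.

\bibitem{LI} T. C. Lubensky and J. Isaacson. Statistics of lattice animals and dilute branched polymers. \emph{Phys. Rev. A} 20, 1979.

\bibitem{Mad} N. Madras. A pattern theorem for lattice clusters. \emph{Ann. Comb.} 3, 1999.

\bibitem{Pan} R. Panis. The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model. Preprint, 2024.

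\bibitem{TH} H. Tasaki and T. Hara. Critical behavior in a system of branched polymers. \emph{Progr. Theoret. Phys. Suppl.} 92, 1987.

\bibitem{Ratio} On the ratio limit theorem for lattice clusters. arXiv:2612.09165, 2026.

\end{thebibliography}

\end{document}
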